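\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Lefschetz pencils and generalized complex four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cavalcanti and Klaasse constructed stable generalized complex structures from homologically essential boundary Lefschetz fibrations over log-symplectic surfaces. We remove both hypotheses, extend the construction to pencils whose fibers end on the type change locus, and prove the converse. Thus a closed four-manifold carries a stable structure with a given nonempty type change locus if and only if it carries such a pencil. We also exhibit almost-complex four-manifolds which admit no generalized complex structure at all, stable or otherwise.
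\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A generalized complex structure \cite{Gu} on a four-manifold $X$ may be symplectic on a dense open set and complex along a curve $D$, its type change locus. When the degeneration along $D$ is transverse the structure is called stable \cite{CG}, and it can be treated as a symplectic form with logarithmic singularities. By the work of Gompf \cite{GS} and Donaldson \cite{Do99}, the closed symplectic four-manifolds are exactly those with a Lefschetz pencil. It is natural to ask for a similar description of the stable ones.

Cavalcanti and Klaasse gave a sufficient condition. They showed in \cite[Theorem 7.1]{CK} that a boundary Lefschetz fibration $f\colon (X,D)\to(\Sigma,Z)$ yields a stable structure if $(\Sigma,Z)$ is log-symplectic and the fiber is nonzero in $H_2(X\setminus D;\R)$. Here $D$ must be coorientable, as is made explicit in \cite{BCK}, where the fibrations over the disk are classified. The theorem was later extended to self-crossing loci \cite{CKW2}. All these fibrations have genus one, so they reach only a small part of the stable four-manifolds (see Example \ref{exa:openbook}).

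In this paper we find a condition which is both necessary and sufficient. A \emph{boundary Lefschetz pencil} on $(X,D)$ is a Lefschetz pencil on $X\setminus D$ which near $D$ has the form $r^2\phi$. Here $r$ is the distance to $D$, and $\phi$ is a circle of branched covers $T^2\to\CP^1$, defined on the normal circle bundle (Definition \ref{defn:pencil}). The regular fibers have unrestricted genus and share a common boundary on $D$. The definition involves only smooth data and has no homological condition. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a closed connected oriented four-manifold and $D\subset X$ a nonempty closed surface. Then $X$ admits a stable generalized complex structure with type change locus $D$ if and only if $(X,D)$ admits a boundary Lefschetz pencil.
\end{thm}

Boundary Lefschetz fibrations correspond to the degenerate case in which $\phi$ is constant on each torus. For them the same proof shows that neither hypothesis of \cite[Theorem 7.1]{CK} is needed. Over the disk, essentialness of the fiber was already observed in \cite{BCK}.

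\begin{thm}\label{thm:fibration}
Let $X$ and $D$ be as above, and let $f\colon (X,D)\to(\Sigma,Z)$ be a boundary Lefschetz fibration over an oriented surface. Then $X$ admits a stable generalized complex structure with type change locus $D$ if and only if $D$ is coorientable.
\end{thm}

Every generalized complex manifold is almost-complex, and it is a long-standing question whether there is any further obstruction. Cavalcanti and Wensink \cite{CW} recently found almost-complex four-manifolds which have no stable structure and no structure of constant type. They leave open whether these have a generalized complex structure of some other kind, for which the type change locus would be singular or nonreduced. We answer the general question in dimension four.

\begin{thm}\label{thm:none}
Let $Q$ be a fake projective plane, $\overline Q$ the same manifold with the opposite orientation, and $N$ any rational homology four-sphere. Then $\overline Q\#(S^1\times S^3)\#N$ is almost-complex, but admits no generalized complex structure, for either orientation and any closed three-form.
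\end{thm}

For stable structures our argument follows the strategy of \cite{CW}, which is to find an exceptional sphere by means of a symplectic completion. The new steps are a choice of manifold on which every type change curve has arithmetic genus one, and a theorem which replaces such curves by stable ones (Theorem \ref{thm:smoothing}).

Throughout, $X$ is a closed connected oriented four-manifold. Symplectic forms and stable structures are required to induce its orientation, and the background three-form is arbitrary. Cohomology has real coefficients unless stated otherwise. References to \cite{CG,CK} use the numbering of the arXiv versions.

\subsection*{Organization of the paper}
In Section \ref{sec:exteriors} we translate stable structures into symplectic forms on the exterior of $D$. In Section \ref{sec:pencils} we define boundary Lefschetz pencils. In Section \ref{sec:gompf} we prove Theorem \ref{thm:fibration} and construct stable structures from pencils. In Section \ref{sec:donaldson} we construct pencils from stable structures, which completes the proof of Theorem \ref{thm:main}. In Section \ref{sec:smoothing} we smooth type change curves of arithmetic genus one. In Section \ref{sec:applications} we give examples and prove Theorem \ref{thm:none}.

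\section{Stable structures and symplectic exteriors}\label{sec:exteriors}

In this section we reduce the existence of a stable structure to a problem on a compact symplectic manifold with boundary. The reduction is a variant of the surgeries in \cite{CG07,GH} and \cite[Section 3.7]{CG}.

Let $D\subset X$ be a closed cooriented surface. A tubular neighbourhood with a fiber metric gives a radius function $r$ and a principal circle bundle $\pi\colon Y\to D$. With $t=\log r$, the punctured neighbourhood becomes a half-cylinder over $Y$. We measure forms near $D$ in a product metric on it, called the \emph{cylindrical metric}. An \emph{exterior} of $D$ is a manifold $W=X\setminus\{r<\eps\}$, and we identify $\partial W$ with $Y$.

Let $\Theta$ be a connection form on $Y$. \emph{Elliptic forms} are generated over the smooth forms by $d\log r$ and $\Theta$. The \emph{elliptic residue} of a two-form is the coefficient of $d\log r\wedge\Theta$ along $D$.

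\begin{thm}[{\cite[Theorem 3.7]{CG}}]\label{thm:CG}
There is a stable structure on $X$ with type change locus $D$ if and only if $D$ is coorientable and, for some choice of $r$, there is a closed nondegenerate elliptic two-form with zero elliptic residue.
\end{thm}

Near $D$ such a form can be written as
\begin{equation}\label{eq:elliptic}
\omega=d\log r\wedge\alpha+\Theta\wedge\beta+\gamma+O(r),
\end{equation}
where $\alpha,\beta,\gamma$ are forms on $D$ and $\alpha,\beta$ are closed. Nondegeneracy along $D$ means that $\alpha\wedge\beta$ is nowhere zero.

\begin{defn}
A \emph{rim fibration} is a map $q=p\circ\pi\colon Y\to\R/\Z$, where $p\colon D\to\R/\Z$ is a submersion with connected fibers on each component of $D$. The components of the level sets of $(t,q)$ are the \emph{rim tori}. We orient them so that $dt\wedge dq\wedge(\text{area form})$ is positive on $X$.
\end{defn}

Replacing $p$ by $-p$ on a component of $D$ reverses the orientation of its rim tori.

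\begin{lem}\label{lem:linear}
Any class in $H^2(Y)$ which is positive on the rim tori has a representative $\sigma=\Theta\wedge\beta$ which is positive on the rim tori. Here $\beta$ is a closed one-form on $D$, and $\Theta$ is a connection form with $d\Theta=n\,dq\wedge\beta$ for a locally constant real function $n$.
\end{lem}

\begin{proof}
Identify a component of $D$ with $\R^2/\Z^2$ so that $p$ is the first coordinate $x$, and let $\Theta_0$ have constant curvature. By the Gysin sequence the class contains $\Theta_0\wedge\beta+c\,dx\wedge dy$, with $\beta$ and $c$ constant. Positivity gives $dx\wedge\beta\neq0$. So the last term is absorbed by adding a constant multiple of $dx$ to $\Theta_0$.
\end{proof}

\begin{lem}\label{lem:glue}
Let $I$ be a compact interval, and let $\eta_0$ and $\eta_1=\eta_0+d\gamma$ be closed two-forms on $I\times Y$ which are positive on the rim tori. For functions $0\le\chi(t)\le1$ and $\kappa(t)\geq0$ put $\eta=\eta_0+d(\chi\gamma)$. Then $\eta+\kappa\,dt\wedge dq$ is closed and positive on the rim tori. It is symplectic wherever $\eta$ is, and wherever $\kappa$ exceeds a constant depending only on $\eta$.
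\end{lem}

\begin{proof}
On a rim torus the form restricts to $(1-\chi)\eta_0+\chi\eta_1$. Its square is $\eta^2+2\kappa\,dt\wedge dq\wedge\eta$, and $dt\wedge dq\wedge\eta>0$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $D$ be coorientable. There is a stable structure on $X$ with type change locus $D$ if and only if there are a rim fibration and a symplectic form on an exterior $W$ which is positive on the rim tori in $\partial W$.
\end{prop}

\begin{proof}
Let $\omega$ be as in \eqref{eq:elliptic}. Approximating $\alpha$ by a closed form with rational periods, we find $p$ such that $dp\wedge\beta$ is nowhere zero. On the rim tori $\omega$ restricts to $\Theta\wedge\beta+O(r)$. This is positive for small $r$ once the sign of $p$ is chosen correctly.

Conversely, a form $\omega$ on $W$ as in the statement is positive on the rim tori in a collar. Apply Lemma \ref{lem:linear} to $[\omega|_Y]$, and interpolate from $\omega$ to $\sigma$ inside the collar by Lemma \ref{lem:glue}. Take $\kappa$ to vanish at the end of the collar facing the interior of $W$, and to be a large constant on the interpolation region and beyond. The result extends over $\{0<r\le\eps\}$ as $\kappa\,d\log r\wedge dq+\Theta\wedge\beta$. This is a nondegenerate elliptic form with zero elliptic residue, so Theorem \ref{thm:CG} applies.
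\end{proof}

\section{Boundary Lefschetz pencils}\label{sec:pencils}

In this section we define the maps in Theorem \ref{thm:main} and describe their fibers. A critical point is of \emph{Lefschetz type} if the map reads $z_1^2+z_2^2$ in orientation-preserving complex charts. A map of closed oriented surfaces is a \emph{positive branched cover} if it locally reads $u\mapsto u^k$, $k\geq1$, in such charts.

\begin{defn}
Given a rim fibration $q$, a \emph{rim map} is a smooth map $\phi\colon Y\to\CP^1=\C\cup\{\infty\}$ with the following properties.
\begin{itemize}
\item[i)] On each rim torus $\phi$ is a positive branched cover with $0$ and $\infty$ as regular values.
\item[ii)] At each ramification point of these covers, $d\arg\phi$ is a positive multiple of $dq$.
\end{itemize}
\end{defn}

\begin{defn}\label{defn:pencil}
A \emph{boundary Lefschetz pencil} on $(X,D)$ consists of a coorientation of $D$, a finite set $B\subset X\setminus D$ and a smooth map $f\colon X\setminus(D\cup B)\to\CP^1$ such that:
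\begin{itemize}
\item[i)] around each point of $B$ we have $f=[z_1:z_2]$ in an orientation-preserving chart;
\item[ii)] all critical points of $f$ are of Lefschetz type;
\item[iii)] near $D$ we have $f=r^2\phi$, for some tubular neighbourhood, rim fibration and rim map.
\end{itemize}
\end{defn}

Blowing up $B$ in $X\setminus D$ gives a manifold $M$ and a map $f\colon M\to\CP^1$ for which the exceptional spheres are sections. Let $\omega_{FS}$ be the Fubini--Study form.

\begin{lem}\label{lem:ends}
Let $f$ be a boundary Lefschetz pencil, with $D\neq\emptyset$.
\begin{itemize}
\item[a)] Near $D$ the map $f$ is a submersion, and $f^*\omega_{FS}\geq0$ on the rim tori. Where equality holds, the rim torus and the fiber have the same oriented tangent plane.
\item[b)] No fiber of $f\colon M\to\CP^1$ has a compact connected component.
\end{itemize}
\end{lem}

\begin{proof}
a) This is clear away from the ramification points. At such a point $d\log\phi=(a+ib)\,dq$ with $b>0$, so $f^*\omega_{FS}$ is a positive multiple of $d\log r\wedge dq$.

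b) Let $G\subset M$ be the union of the compact connected components of fibers. Such a component has a compact neighbourhood whose frontier misses its fiber, and hence misses all nearby fibers. So $G$ is open.

The link $\Gamma=\phi^{-1}(\infty)$ is nonempty, and $1/\phi$ is a normal coordinate along it. Let $\Delta\subset\C^*$ be a closed disk. For small $\eps$ the equation $r^2\phi=y$, with $y\in\Delta$ and $r\le\eps$, forces $1/\phi$ to be small. Hence
\[
f^{-1}(\Delta)\cap\{r\le\eps\}\cong\Delta\times\Gamma\times(0,\eps].
\]
So over $\Delta$ the map $f$ is a Lefschetz fibration with compact bordered fibers, with half-open annuli attached along their boundaries. It follows that $G\cap f^{-1}(\Delta)$ is a union of connected components of $f^{-1}(\Delta)$. Thus $G$ meets the connected dense set $f^{-1}(\C^*)$ in a proper open and closed subset, and $G$ is empty.
\end{proof}

By a) there are finitely many critical points. The proof of b) shows that the regular fibers over $\C^*$ are surfaces of finite type, whose ends all converge to the curves $\pi(\Gamma)\subset D$.

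\section{Constructing stable generalized complex structures}\label{sec:gompf}

In this section we prove Theorem \ref{thm:fibration} and one direction of Theorem \ref{thm:main}. We need the argument of Thurston and Gompf \cite[Theorem 10.2.18]{GS} in a form which allows noncompact fibers. The \emph{irreducible components} of a nodal fiber are the components of its normalization.

\begin{lem}\label{lem:thurston}
Let $f\colon M^4\to\Sigma^2$ be a map of oriented manifolds with finitely many critical points, all of Lefschetz type. Let $\omega_\Sigma$ be an area form, and let $c\in H^2(M)$ be positive on every compact irreducible component of every fiber. For each compact set $K\subset M$ there is a closed form $\eta$ in the class $c$ which is positive on $\ker df$ at the regular points in $K$, and such that $f^*\omega_\Sigma+s\eta$ is symplectic on $K$ for all small $s>0$.
\end{lem}

\begin{proof}
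Represent $c$ by a form $\xi$ which is the standard K\"ahler form near each critical point, in a Lefschetz chart. By the hypothesis on $c$, the normalization of $f^{-1}(y)$ has an area form which is cohomologous to $\xi$ and equals $\xi$ near the nodes. The difference has a primitive vanishing near the nodes. Extend this to a one-form $\alpha_y$ on $M$ which vanishes near all critical points. By compactness, $\xi+d\alpha_y$ is positive on $\ker df$ at the regular points of $K\cap f^{-1}(V_y)$, for some neighbourhood $V_y$ of $y$.

Take a finite partition of unity $\{\psi_i\}$ near $f(K)$ subordinate to sets $V_{y_i}$, and put $\eta=\xi+d\sum(\psi_i\circ f)\alpha_{y_i}$. On $\ker df$ this is a convex combination of positive forms. Near the critical points $f^*\omega_\Sigma+s\eta$ is K\"ahler. Elsewhere on $K$ its square $2s\,f^*\omega_\Sigma\wedge\eta+s^2\eta^2$ is positive for small $s$.
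\end{proof}

\begin{lem}\label{lem:class}
A class $c$ as in Lemma \ref{lem:thurston} exists in each of the following cases:
\begin{itemize}
\item[a)] no fiber has a compact connected component;
\item[b)] $f$ is proper with connected fibers, and $\Sigma$ is connected and noncompact.
\end{itemize}
\end{lem}

\begin{proof}
Let $C_i$ be the compact irreducible components of one fiber. Each has intersection number zero with the whole fiber, so
\[
\Big(\sum a_iC_i\Big)^2=-\sum_{\text{nodes}}(a'-a'')^2 .
\]
Here $a',a''$ are the coefficients of the two branches at the node, taken to be zero on noncompact components. Components of different fibers are orthogonal.

In case a), compact irreducible components occur only in the finitely many singular fibers, and their intersection matrix is negative definite. So the Poincar\'e dual of a suitable combination of them takes the value $1$ on each.

In case b), choose sections over small disks around the critical values. Up to homotopy $\Sigma$ is obtained from these disks by attaching cells of dimension at most one. As the fibers are connected, the sections extend to a global one. It is properly embedded, and its dual class $c_0$ takes the value $1$ on each fiber. The kernel of the intersection matrix of a fiber is spanned by $\sum C_i$. So by adding to $c_0$ duals of the $C_i$ we can prescribe any values on the $C_i$ with sum $1$.
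\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: pencils give stable structures]
Let $\widetilde W\subset M$ be the blow-up at $B$ of an exterior $W$ with $\eps$ small. By Lemmas \ref{lem:ends} and \ref{lem:class} we may apply Lemma \ref{lem:thurston} with $K=\widetilde W$. On the rim tori in $\partial W$ we have $f^*\omega_{FS}\geq0$, and $\eta>0$ where equality holds. By compactness, the symplectic form $f^*\omega_{FS}+s\eta$ is positive on them for small $s$. It is also positive on the exceptional spheres for small $s$, since these are sections. Blowing them down symplectically gives a form on $W$ which is unchanged near $\partial W$. Now apply Proposition \ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
Coorientability is necessary by Theorem \ref{thm:CG}, so assume it. As $\Sigma$ is oriented, $Z$ is coorientable. By \cite[Proposition 5.15]{CK} there are then tubular neighbourhoods in which $f=(r^2,f|_D\circ\pi)$, where $f|_D\colon D\to Z$ is a submersion. Hence there is a rim fibration whose rim tori are oriented components of fibers of $f$.

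The restriction of $f$ to $X\setminus D$ is a proper Lefschetz fibration onto a component of $\Sigma\setminus Z$. It lifts to a fibration with connected fibers over a finite cover \cite[Proposition 8.1.9]{GS}. This cover is noncompact because $D\neq\emptyset$. Lemmas \ref{lem:class} and \ref{lem:thurston} give a symplectic form on $W$ which is positive on the rim tori, and Proposition \ref{prop:criterion} applies.
\end{proof}

\section{Constructing boundary Lefschetz pencils}\label{sec:donaldson}

In this section we prove the other direction of Theorem \ref{thm:main}. We embed $W$ in a closed symplectic manifold in which a collar of $Y$ is K\"ahler. We then find a Donaldson pencil which is exactly holomorphic on the collar, and modify it there to create the required ends. Fix a stable structure with $D\neq\emptyset$, and let $q$ and $(W,\omega)$ be given by Proposition \ref{prop:criterion}.

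\subsection{Completions with a K\"ahler collar}

Symplectic completions were constructed in \cite[Section 3.7]{CG}; see also \cite{El,CW}. We use the following version.

Let $\tau_a,\tau_b$ be the standard right-handed Dehn twists on $T^2$. Since $(\tau_a\tau_b)^6=1$, every element of $SL(2,\Z)$ is a positive word in which both occur. So each component of $Y$, fibered by $q$ and oriented as $\partial\{r\le\eps\}$, bounds a genus one Lefschetz fibration over the disk with irreducible fibers and $H_1=0$. Let $P$ be a disjoint union of such fibrations, one for each component, and put $\wh X=W\cup_YP$.

\begin{prop}\label{prop:completion}
There are a symplectic form $\wh\omega$ on $\wh X$ with $[\wh\omega]/2\pi$ integral, a compatible almost-complex structure $J$ and an open interval $I$ in the collar of $Y$ in $W$, such that on $I\times Y$ the structure $J$ is integrable and $w=e^{2\pi(t+iq)}$ is holomorphic.
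\end{prop}

\begin{proof}
Enlarge $P$ by a collar in $W$ on which the rim tori are symplectic. As $H^3(P,\partial P)=H_1(P)=0$, the class of $\omega$ on the collar extends over $P$. By Lemma \ref{lem:thurston} the extension contains a symplectic form which is positive on the fibers, because the area form of the disk is exact. Lemma \ref{lem:glue}, with $\kappa$ compactly supported in the collar, glues this form to $\omega$. Perturb and rescale the result so that its class divided by $2\pi$ is integral.

Now use Lemmas \ref{lem:linear} and \ref{lem:glue} again, with $\chi$ and $\kappa$ compactly supported in the collar and $\int\kappa\,dt\in2\pi\Z$. This preserves integrality, and on some $I\times Y$ it gives $\wh\omega=\kappa\,dt\wedge dq+\Theta\wedge\beta$ with $\kappa>0$. Choose a constant $A$ with $A>nt$ on the collar, and declare
\[
\zeta=dt+i\,dq,\qquad\vartheta=\Theta+i(A-nt)\beta
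\]
to be of type $(1,0)$. Then $d\zeta=0$ and $d\vartheta=-in\,\zeta\wedge\beta$, so this structure is integrable. It is compatible with $\wh\omega$, since
\[
\wh\omega=\tfrac i2\big(\kappa\,\zeta\wedge\bar\zeta+(A-nt)^{-1}\vartheta\wedge\bar\vartheta\big).
\]
Shrink $I$ and extend the structure to a compatible $J$ on $\wh X$.
\end{proof}

In particular the rim tori in $I\times Y$ are complex curves.

\subsection{Pencils which are holomorphic on the collar}

Let $L\to\wh X$ be a Hermitian line bundle with a connection of curvature $-i\wh\omega$. It is holomorphic over $I\times Y$. In this subsection norms, balls and volumes refer to the metric $g_k=k\,\wh\omega(\cdot,J\cdot)$, and constants are independent of $k$.

\begin{thm}[Donaldson \cite{Do99}; see also \cite{Au1,Au2}]\label{thm:donaldson}
There are constants $\gamma,C_j>0$ and, for all large $k$, sections $s=(s_0,s_1)$ of $\C^2\otimes L^k$ with $|\nabla^js|\le C_j$ and $|\nabla^j\dbar s|\le C_jk^{-1/2}$ for all $j\geq 0$, such that $s$ and $f=[s_0:s_1]$ satisfy:
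\begin{itemize}
\item[i)] where $|s|\le\gamma$, the derivative $\nabla s$ has an inverse of norm at most $\gamma^{-1}$;
\item[ii)] where $s\neq0$ and $|\partial f|\le\gamma$, the derivative $\nabla\partial f$ has an inverse of norm at most $\gamma^{-1}$.
\end{itemize}
\end{thm}

By i), where $0<|s|\le\gamma$ we have $|\partial f|\geq c/|s|$ and $|\dbar f|\le Ck^{-1/2}/|s|$. So ii) only concerns a region in which $|s|$ is bounded below. Consequently both conditions survive, with a smaller $\gamma$, if $s$ is changed by $O(k^{-1/2})$ in $C^2$.

For closed K\"ahler manifolds the next lemma goes back to \cite{Do96}. To localize it we use the weighted estimate for minimal solutions due to Donnelly--Fefferman and Berndtsson; see \cite{De}.

\begin{lem}\label{lem:hol}
For any open interval $I'\Subset I$, the sections in Theorem \ref{thm:donaldson} can be chosen to be holomorphic on $I'\times Y$.
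\end{lem}

\begin{proof}
Choose $I'\Subset I_1\Subset I$ and put $U=I_1\times Y$. A convex exhaustion function of $t\in I_1$ is plurisubharmonic, so $U$ is a weakly pseudoconvex K\"ahler manifold. We use the H\"ormander--Demailly theorem \cite{Dem}: if the curvature of a Hermitian line bundle on such a manifold, plus the Ricci form, is at least half the K\"ahler form, then for each $\dbar$-closed $(0,1)$-form $\alpha$ in $L^2$ the minimal solution of $\dbar v=\alpha$ satisfies $\|v\|\le C\|\alpha\|$, with $C$ universal.

Let $\alpha=\dbar s_i$, and let $v$ be the minimal solution in $L^2(U,L^k)$. Fix an embedding of $\wh X$ in a Euclidean space with norm $|\cdot|_E$. For $x\in U$ and a small $\delta>0$ put
\[
\psi(y)=-\delta\sqrt{1+k|y-x|_E^2}.
\]
Then $|d\psi|+|\nabla d\psi|\le C\delta$, and $\int e^\psi$ is bounded independently of $k$ and $x$. For $\delta$ small and $k$ large, the curvature hypothesis holds when the metric of $L^k$ is multiplied by $e^{-\psi}$. In this weighted metric $ve^\psi$ is orthogonal to the holomorphic sections. It is therefore the minimal solution for the datum $e^\psi(\alpha+v\,\dbar\psi)$, and
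\[
\int_U|v|^2e^\psi\le C\int_U|\alpha|^2e^\psi+C\delta^2\int_U|v|^2e^\psi .
\]
Fixing $\delta$ small we obtain $\int_U|v|^2e^\psi\le C/k$. Elliptic estimates on the unit ball about $x$ now give $|\nabla^jv(x)|\le C_j'k^{-1/2}$, uniformly for $x$ in a compact subset of $U$. Replace $s_i$ by $s_i-\chi v$, where $\chi$ is a fixed cutoff supported in $U$ and equal to $1$ on $I'\times Y$.
\end{proof}

\begin{prop}\label{prop:closedpencil}
There is a Lefschetz pencil $f$ on $\wh X$ which is meromorphic on $I''\times Y$ for some open interval $I''$, and has positive degree on each rim torus there that contains no base point.
\end{prop}

\begin{proof}
We carry out the last step of \cite{Do99}, to check that it does not disturb the collar. Take $s$ as in Lemma \ref{lem:hol}, and $I''\Subset I'$. At a zero of $s$, condition i) shows that $(s_0,s_1)$ is an orientation-preserving chart in a trivialization of $L^k$. So the base points are standard.

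By ii) and the bounds on derivatives, the zeros of $\partial f$ are uniformly separated. Moreover, for small $\rho$, the norm $|\partial f|$ is bounded below outside the $\rho/2$-balls about them. So $f$ is a submersion outside these balls for large $k$. About each zero choose approximately isometric coordinates $z$ in which $J$ is standard up to $O(k^{-1/2})$, and an affine coordinate on $\CP^1$ centered at its image. Then $f=Q+R$, where $Q$ is a complex quadratic form and
\[
|dQ|\geq c|z|,\qquad|R|\le C(|z|^3+k^{-1/2}|z|),\qquad|dR|\le C(|z|^2+k^{-1/2}).
\]
Cut off $R$ so that it vanishes for $|z|\le\rho/2$ and is unchanged for $|z|\geq\rho$. On the shell in between, the differential is $dQ+O(\rho^2+k^{-1/2})$, which is onto for $\rho$ small and $k$ large. This leaves a single Lefschetz critical point in the ball.

If the ball lies in $I'\times Y$ we omit this modification, as $f$ is then holomorphic with a single nondegenerate critical point. The remaining balls miss $I''\times Y$ for large $k$. Finally, the degree of $f$ on a rim torus without base points is the degree of $L^k$ on it.
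\end{proof}

\subsection{Creating the ends}

\begin{proof}[Proof of Theorem \ref{thm:main}: stable structures give pencils]
Let $f$ be as in Proposition \ref{prop:closedpencil}. In each component of $I''\times Y$ choose a rim torus without base points or critical points. After a M\"obius transformation, $0$ and $\infty$ are regular values of $f$ restricted to each of these tori. From now on we work in one component.

Call a rim torus bad if it contains a base point or a critical point, or if $f$ restricted to it has a multiple zero or pole. The corresponding values of $w$ form the image of an analytic set under a proper holomorphic map. They do not fill the annulus, so they are discrete. After translating $t$ we may thus assume that there are no bad tori for $|t|\le\delta$. The ramification points of $f$ on the rim tori with $|t|\le\delta$ form a compact set on which $f\neq0,\infty$. So $d\log f$ is bounded on this set.

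Discard the part of $\wh X$ below $t=-\delta$ and attach $(-\infty,-\delta]\times Y$ instead. Doing so in every component gives a manifold diffeomorphic to $X\setminus D$. Let $\chi(t)$ be a cutoff equal to $1$ for $|t|\le\delta/2$ and to $0$ for $|t|\geq\delta$. Let $\lambda(t)$ be a smooth nondecreasing function equal to $t$ for $t\geq-\delta/2$ and to $-\delta$ for $t\le-\delta$. For a large integer $N$ define
\[
\hat f(t,y)=h\cdot f(\lambda(t),y),\qquad
h=\begin{cases}1/(1+\chi w^{-N})&t\geq0,\\ w^N/(1+\chi w^N)&t\le0.\end{cases}
\]
For $|t|\le\delta/2$ both expressions equal $w^N/(1+w^N)$. For $t\geq\delta$ we have $\hat f=f$. We examine the remaining regions in turn.

For $\delta/2\le t\le\delta$ we have $\hat f\to f$ in $C^1$ as $N\to\infty$. So $\hat f$ is a submersion there.

For $t\le-\delta/2$ the function $h$ is finite, nonzero and constant on each rim torus. So $\hat f$ is a submersion away from the ramification points on these tori. At those points $d\log\hat f=2\pi N(dt+i\,dq)+O(1)$, which is also onto for large $N$.

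For $|t|\le\delta/2$ the map $\hat f=[w^Nf:1+w^N]$ is meromorphic. Its base points are given by $f=1+w^N=0$. They are standard, since $f$ has simple zeros on each rim torus. The critical set is analytic, and it is compact by the previous two paragraphs. Hence it lies in finitely many rim tori. It meets each of them in a finite set. Indeed, if $1+w^N\neq0$ on the torus then $\hat f$ is nonconstant on it, and otherwise $1/\hat f$ vanishes simply along the torus away from the zeros and poles of $f$. So there are finitely many critical points. Near each we add a small generic linear function, cut off in a small ball, which replaces it by finitely many Lefschetz critical points.

Finally, for $t\le-\delta$ we have $\hat f=e^{2\pi Nt}\phi$ with $\phi=e^{2\pi iNq}f(-\delta,\cdot)$. On each rim torus $\phi$ is a nonconstant meromorphic function with simple zeros and poles. At its ramification points $d\arg\phi=(2\pi N+O(1))\,dq$. So $\phi$ is a rim map for large $N$. Choose the identification with $X\setminus D$ so that $r^2=e^{2\pi Nt}$ for $t\ll0$. Then $\hat f$ is a boundary Lefschetz pencil on $(X,D)$.
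\end{proof}

\section{Smoothing the type change locus}\label{sec:smoothing}

In this section we consider generalized complex structures on $X$ which need not be stable. The type has constant parity, and here we assume that it is even.

By Bailey's theorem \cite{Ba}, near a point of type two the canonical bundle is generated by $e^B(h+dz_1\wedge dz_2)$. Here $(z_1,z_2)$ are complex coordinates, $h$ is holomorphic and $B$ is a real two-form. So either the type is two everywhere and $X$ is a complex surface, or the set $D$ of points of type two is locally a complex curve. Assume the latter. On $X\setminus D$ the canonical bundle is generated by $e^\Omega$, where $d\Omega$ is minus the background three-form, $\omega=\im\Omega$ is symplectic, and in the above charts
\[
\Omega=B+h^{-1}dz_1\wedge dz_2 .
\]
The functions $h$ of two charts differ by a smooth nonvanishing factor, and the complex structures of the charts agree on $TX|_D$. In fact $D$ is a compact complex curve \cite{BG}, and its irreducible components $C$ come with multiplicities. The \emph{arithmetic genus} $p_a(C)$ is the genus of the surface obtained by replacing each singular point of $C$ by its Milnor fiber. If $p_a(C)=1$, then $C$ is a smooth torus or a sphere with one node or one ordinary cusp.

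\begin{thm}\label{thm:smoothing}
Suppose that every connected component of $D$ is an irreducible curve of arithmetic genus one, of any multiplicity. Then $X$ admits a stable structure.
\end{thm}

Reduced curves with normal crossings were smoothed in \cite[Theorem 5.12]{CKW1}. To allow multiplicities we use the following notion.

Let $C$ be a smooth surface with local defining submersions $g$ to $\C$, any two of which differ by a smooth nonvanishing factor. A closed complex two-form is \emph{polar of order $m\geq1$} along $C$ if locally
\begin{equation}\label{eq:polar}
\Omega=g^{1-m}(d\log g\wedge\eta+\xi),
\end{equation}
where $\eta$ and $\xi$ are smooth and $\eta\wedge\bar\eta$ is nowhere zero on $TC$. In the cylindrical metric, with $r=|g|$, the forms $\eta$ and $\xi$ differ by $O(r)$ from their restrictions to $C$. Hence $r^{m-1}\im\Omega$ is uniformly nondegenerate near $C$. If $m=1$, then $\im\Omega$ is a nondegenerate elliptic form with zero elliptic residue.

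\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
We modify $\omega$ near each component $C$ of $D$ so that Theorem \ref{thm:CG} applies. Let $m$ be the multiplicity of $C$. The background three-form is exact near $C$. So after adding a smooth real form we may assume that $\Omega$ is closed there. Then $\Omega$ is polar of order $m$ along the smooth part of $C$.

\smallskip
\emph{Step 1: removing the singular point.} Suppose that $C$ is singular. In a ball about the singular point we have $\Omega=B+g^{-m}\Phi$, where $B$ is real and closed, $\Phi$ is a holomorphic volume form, and $g=z_1z_2$ or $g=z_1^2-z_2^3$. Let $S$ be a closed spherical shell in the ball. It meets $C$ in two annuli or in one. Near each annulus there are holomorphic coordinates $(g,u)$: take $u=z_1$ or $z_2$ for the node, and $u=z_1/z_2$ for the cusp.

Write $\Phi=\varphi(g,u)\,dg\wedge du$, and let $\Pi(g)=\oint\varphi(g,u)\,du$ be the period around the annulus. The form $\Phi/dg$ is closed on the Milnor fibers. By Stokes' theorem, $\Pi=0$ for the cusp, while for the node the two periods agree up to sign. For the node $\Pi(0)\neq0$, since $\Phi/dg$ has a simple pole on each branch. In both cases we can therefore choose $c_\eps=O(\eps)$ such that, on each annulus,
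\begin{equation}\label{eq:period}
\frac{\Pi^{(m-1)}(\eps)-\Pi^{(m-1)}(0)}{(m-1)!}+c_\eps\Pi(\eps)=0 .
\end{equation}
Put $\Phi_\eps=\big((g-\eps)^{-m}+c_\eps(g-\eps)^{-1}\big)\Phi$. For small $\eps\neq0$ this is a nowhere vanishing meromorphic form, with a pole of order $m$ along the smooth curve $\{g=\eps\}$.

Let $\psi_\eps$ be a flow on the ball which equals $(g,u)\mapsto(g+\eps,u)$ near $C\cap S$ for small $\eps$. Near $C\cap S$ we expand
\[
\psi_\eps^*\Phi_\eps-g^{-m}\Phi=\sum_{j\geq-m}g^j\,dg\wedge\theta_j,
\]
where the $\theta_j$ are holomorphic one-forms in $u$. The period of $\theta_{-1}$ is the left side of \eqref{eq:period}, so $\theta_{-1}=da$ for some function $a(u)$. Thus the difference has the primitive
\[
\sum_{j\neq-1}\frac{g^{j+1}}{j+1}\,\theta_j-a\,d\log g .
\]
Cut this off away from $C$ and subtract its differential. What remains is a smooth closed two-form on $S$ of size $O(\eps)$, which has a smooth primitive of size $O(\eps)$ because $H^2(S)=0$. Altogether $\psi_\eps^*\Phi_\eps-g^{-m}\Phi=d\gamma$ on $S\setminus C$, where $g^{m-1}\gamma$ is a combination of $d\log g$ and smooth forms with smooth coefficients of size $O(\eps)$.

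Let $\chi$ equal $1$ near the inner boundary of $S$ and $0$ near the outer one. Replace $\Omega$ by $\Omega+d(\chi\gamma)$ on $S$, and by $B+\psi_\eps^*\Phi_\eps$ inside $S$. On $S$ this changes $\eta$ and $\xi$ in \eqref{eq:polar} by $O(\eps)$. So for small $\eps$ the new form has symplectic imaginary part, and it is polar of order $m$ along a smooth torus. We again call these $\Omega$ and $C$. If $m=1$ we are done.

\smallskip
\emph{Step 2: reducing the multiplicity.} Let $C$ be a smooth torus and $m\geq2$. Multiplying $g$ by a function $v$ multiplies $\eta|_C$ by $v^{m-1}$. So $\eta|_C$ spans the $(1,0)$-forms of a complex structure on $C$. Let $\mu$ be a nonzero holomorphic one-form for this structure. The condition $\eta|_C=\mu$ trivializes the $(m-1)$st power of the normal bundle. Extending the trivialization, we obtain a function $G$ near $C$ which is locally equal to $g^{m-1}$, for defining functions $g$ with $\eta|_C=\mu$.

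These $g$ are unique up to roots of unity. So $r=|g|$ and $d\log g$ are globally defined. Together with a projection to $C$ they make the neighbourhood a flat disk bundle, with connection form $\Theta=d\arg g$. Differentiating \eqref{eq:polar} gives
\[
0=-d\log g\wedge\big((m-1)\xi+d\eta\big)+d\xi .
\]
So $(m-1)\xi+d\eta$ restricts to zero on $C$. As $d\mu=0$ we get $\xi|_C=0$, and therefore
\[
\Omega=\Omega_0+O(r^{2-m}),\qquad\Omega_0=G^{-1}\,d\log g\wedge\mu .
\]

The form $\im(\Omega-\Omega_0)$ is closed. By the Gysin sequence its class on a fixed level $\{r=r_0\}$ contains a form $\sigma=\Theta\wedge\beta+\beta'$, with $\beta$ and $\beta'$ closed forms on $C$. Integrating in the radial direction from $r_0$ gives
\[
\omega=\im\Omega_0+\sigma+d\gamma,\qquad|\gamma|+|d\gamma|=O(r^{2-m}|\log r|).
\]
The terms $\sigma$, $\gamma$ and $d\gamma$ are all $o(r^{1-m})$. So for small $r_1$ we can cut off $\gamma$ on $\{r_1\le r\le2r_1\}$ while keeping the form symplectic. It then equals $\im\Omega_0+\sigma$ for $r\le r_1$.

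Now put $\Omega_\eps=(G+\eps)^{-1}d\log g\wedge\mu$. The function $\big((G+\eps)^{-1}-G^{-1}\big)/((m-1)G)$ of $G$ has no residue at infinity. So on $\{r_1/2\le r\le r_1\}$ we have $\Omega_\eps-\Omega_0=d(\Lambda_\eps(G)\mu)$, with $\Lambda_\eps$ holomorphic and of size $O(\eps)$. Cutting off $\Lambda_\eps$, for $\eps\neq0$ small compared with $r_1^{m-1}$, gives a symplectic interpolation to $\im\Omega_\eps+\sigma$.

On $\{r\le r_1\}$ we have $|G+\eps|^{-1}\geq\frac12r_1^{1-m}$, while $\sigma$ is bounded. So $\im\Omega_\eps+\sigma$ is uniformly nondegenerate there, provided $r_1$ was chosen small. The form $\Omega_\eps$ is polar of order one along the disjoint smooth cooriented surfaces $C$ and $\{G=-\eps\}$, and has no other poles. Hence $\im\Omega_\eps+\sigma$ is a nondegenerate elliptic form with zero elliptic residue along both. Theorem \ref{thm:CG} now gives a stable structure.
\end{proof}

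\section{Examples and applications}\label{sec:applications}

In this section we show that pencils cannot be replaced by fibrations in Theorem \ref{thm:main}, and we prove Theorem \ref{thm:none}.

\begin{exa}\label{exa:openbook}
Let $M$ be a closed oriented three-manifold. Choose an open book with binding $K$, fibration $\theta$, and area-preserving monodromy which is the identity near the boundary. Put $X=S^1\times M$ and $D=S^1\times K$. With $s$ the coordinate on $S^1$, the exterior of $D$ carries the symplectic form $ds\wedge d\theta+\omega_{\rm page}$. This is nondegenerate on the rim tori of the projection $D\to K$. By Proposition \ref{prop:criterion} and Theorem \ref{thm:main}, $(X,D)$ has a stable structure and a boundary Lefschetz pencil.

On the other hand, suppose that a four-manifold has a boundary Lefschetz fibration with $D\neq\emptyset$. The connected fibers are tori containing the meridians of $D$, and the base is an open surface. So the fundamental group has an abelian normal subgroup with free quotient. This fails for $\Z\times\pi_1(M)$ when $M$ is hyperbolic. In that case neither $X$ nor any of its blow-ups has such a fibration.
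\end{exa}

Write $e$ and $\sign$ for the Euler characteristic and the signature. The next obstruction is of the kind found in \cite{CW}. We include a proof of the case we need.

\begin{prop}\label{prop:sphere}
Let $X$ have a stable structure with $D\neq\emptyset$, such that every component of $D$ has self-intersection zero. If $2e(X)+3\sign(X)<0$, then $X$ contains an embedded sphere of self-intersection $-1$.
\end{prop}

\begin{proof}
The rim fibration has trivial monodromy. So in Proposition \ref{prop:completion} we may take each component of $P$ to be an elliptic K3 surface with a neighbourhood of a regular fiber removed. This piece is spin and has $e=24$, $\sign=-16$ and $b^+=2$. Hence $b^+(\wh X)>1$, and the canonical class $K$ of $\wh X$ satisfies $K^2=2e(X)+3\sign(X)<0$.

Let $J$ be as in Proposition \ref{prop:completion}. By Taubes' theorems \cite{Ta94,Ta96}, on a closed symplectic four-manifold with $b^+>1$ a nonzero canonical class is represented by a $J$-holomorphic curve, for every compatible $J$. So $K=\sum m_jS_j$ with $m_j>0$ and the $S_j$ distinct irreducible curves. One of them, say $S=S_1$, has $K\cdot S<0$. Positivity of intersections gives $m_1S^2\le K\cdot S<0$. By adjunction, $S$ is an embedded sphere with $S^2=-1$.

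Fix $t\in I$. Each rim torus $F\subset\{t\}\times Y$ is $J$-holomorphic, with $F^2=K\cdot F=0$. Since all $S_j\cdot F\geq0$, we get $S\cdot F=0$, and so $S$ misses $F$. Thus $S$ misses $\{t\}\times Y$. It cannot lie on the side of $P$, which is spin. So it lies in $W\subset X$.
\end{proof}

A fake projective plane is a complex surface $Q\neq\CP^2$ with the Betti numbers of $\CP^2$. Such surfaces exist \cite{Mu}, and they are compact quotients of the complex ball \cite{Ya}. In particular they are negatively curved and have residually finite fundamental group.

\begin{proof}[Proof of Theorem \ref{thm:none}]
Let $X=\overline Q\#(S^1\times S^3)\#N$. Then $e(X)=1$ and $\sign(X)=-1$, and $H^2(X;\Z)$ is generated modulo torsion by a class $h$ with $h^2=-1$. Any integral lift of $w_2(X)$ is an odd multiple of $h$ modulo torsion. Subtracting an even multiple of $h$ gives a lift with square $-1=2e(X)+3\sign(X)$. So $X$ is almost-complex by Wu's criterion. The opposite orientation is not almost-complex, since for it $e+\sign=2$ is not divisible by four.

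The collapse map $X\to Q$ is an isomorphism on $H_2(\,\cdot\,;\R)$. The manifold $Q$ is aspherical, and by Preissmann's theorem the abelian subgroups of $\pi_1(Q)$ are cyclic. Therefore:
\begin{equation}\label{eq:null}
\text{every map from $S^2$ or $T^2$ to $X$ is zero on $H_2(\,\cdot\,;\R)$.}
\end{equation}
Suppose that $X$ has a generalized complex structure. There are four cases.

\smallskip
\emph{The type is odd.} Then it is one everywhere, so $TX$ is a sum of two oriented plane bundles. This makes both orientations almost-complex, which is false.

\smallskip
\emph{The type is zero everywhere.} Then $X$ is symplectic, necessarily with its almost-complex orientation. This contradicts $b^+(X)=0$.

\smallskip
\emph{The type is two everywhere.} Then $X$ is a complex surface. A connected cover $Q'\to Q$ of finite degree $d\geq2$ induces a cover
\[
X'=\overline{Q'}\,\#\,d\big((S^1\times S^3)\#N\big)
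\]
of $X$. This is a complex surface with $c_1^2=-d$ and $b_1\geq2$. It also satisfies \eqref{eq:null}, so it is minimal and not ruled. By the Enriques--Kodaira classification \cite{BHPV}, a minimal surface with $c_1^2<0$ is ruled or has $b_1=1$. This is a contradiction.

\smallskip
\emph{The type changes along a curve $D$.} Choose a maximal positive definite subbundle of $TX\oplus T^*X$ which is invariant under the generalized complex structure. It projects isomorphically to $TX$, and so defines an almost-complex structure $J$. At points of $D$ the generalized complex structure preserves $T^*X$, and the map it induces on the quotient $TX$ is $J$. So, after changing its sign if necessary, $J$ agrees along $D$ with the complex structure of Bailey's charts. Since $c_1(J)^2=-1$, we have $c_1(J)=\pm h$ modulo torsion.

Let $C$ be an irreducible component of $D$, dual to $ah$ modulo torsion, with $a\in\Z$. The adjunction formula holds for $C$, as one sees by replacing its singular points by their Milnor fibers. It reads
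\[
2p_a(C)-2=C^2-c_1(J)\cdot C=-a^2\pm a\le0 .
\]
So the normalization of $C$ is a sphere or a torus. By \eqref{eq:null} we get $a=0$, and hence $p_a(C)=1$. Distinct components then have intersection number zero, so they are disjoint by positivity of intersections in Bailey's charts.

Theorem \ref{thm:smoothing} now gives a stable structure on $X$. Its type change locus is nonempty because $b^+(X)=0$. It consists of tori, which have self-intersection zero by \eqref{eq:null}. By Proposition \ref{prop:sphere}, $X$ contains a sphere of self-intersection $-1$. This contradicts \eqref{eq:null}.
\end{proof}

\begin{rem}
Surgery on a loop in $S^1\times S^3$ produces rational homology spheres $N$ with any finite cyclic first homology. So Theorem \ref{thm:none} gives infinitely many homotopy types. The proof relies on the fundamental group, and we do not know whether simply connected examples exist.
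\end{rem}

\end{document}
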